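\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\SW}{\mathrm{SW}}

\begin{document}
\title{Airy fluctuations in the six-vertex model without monotonicity}
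\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the outer paths of the six-vertex model with domain wall boundary conditions converge to the parabolic Airy line ensemble along the arctic curve, for all weights in the disordered phase $|\Delta|<1$. In particular, the frozen boundary has Tracy--Widom fluctuations of order $N^{1/3}$. This was known for $c\ge\max(a,b)$, where the model is monotone.

In place of monotonicity we use a Markov map which carries an auxiliary spectral parameter through the whole lattice by local random updates coming from the Yang--Baxter equation. The paths before and after the map interlace, and given either family, each path of the other one is a random walk confined between its two neighbors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The domain wall six-vertex model}

Consider the grid of vertices $(i,j)$, $1\le i,j\le N$. A configuration of the six-vertex model with \emph{domain wall boundary conditions} is a family of $N$ up-right paths. One path enters each row from the left, and one leaves each column at the top. The paths do not cross and do not share edges, but two of them may touch at a vertex. A vertex has weight $a$ if it is visited by no path or by two paths, $b$ if a single path goes straight through it, and $c$ if a single path turns there. The probability of a configuration is proportional to the product of these weights.

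We work in the \emph{disordered phase}, where $\Delta=(a^2+b^2-c^2)/(2ab)$ lies in $(-1,1)$. Up to a common factor,
\begin{equation}\label{eq:abc}
a=\sin\alpha,\qquad b=\sin\beta,\qquad c=\sin(\alpha+\beta),\qquad \alpha,\beta>0,\quad \alpha+\beta<\pi .
\end{equation}
Number the paths starting from the southeast, and set $X_k(n)=i-j$, where $(i,j)$ is the point of the $k$-th path with $i+j=n$. We call $n$ the time. Then $X_1\ge X_2\ge\ldots$ are paths with steps $\pm1$, and $X_1$ bounds the frozen (empty) southeast corner. The other three corners are obtained by rotations, which at most exchange $a$ and $b$.

The model was introduced in \cite{Kor82}, and its partition function was computed in \cite{Ize87}. For $\Delta=0$ it is equivalent to domino tilings of the Aztec diamond. There the frozen boundary converges to an ellipse \cite{JPS98}, and its fluctuations converge to the Airy process \cite{Joh05}. For general weights the limiting \emph{arctic curve} was predicted in \cite{CP10} and rederived by the tangent method in \cite{CS16}. The fluctuations along the curve are expected to be the same as for $\Delta=0$, see \cite{ACJ23} and the simulations in \cite{LKV23}.

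For $a=b=c$ the arctic curve was established in \cite{Agg20}, the law of the maximum of $X_1$ in \cite{ACJ23}, and convergence to the Airy line ensemble in \cite{Lia26}. The strongest result on these fluctuations known to us is the recent preprint \cite{Arc26}, which proves convergence to the Airy line ensemble for $a,b\le c$. Limit shapes are studied in \cite{Buf26}. At the four points where the curve touches the square the fluctuations are of a different kind, and were found in \cite{GL23} for all $\Delta<1$.

\subsection{The arctic curve}

Put $\omega=\pi/(\alpha+\beta)$, and for $0<w<\alpha$ define
\begin{equation}\label{eq:xyF}
x(w)=\frac{\sin(\alpha-w)}{\sin(\beta+w)},\qquad
y(w)=\frac{\sin w}{\sin(\alpha+\beta-w)},\qquad
F(w)=\log\frac{\sin w\,\sin\omega(\alpha-w)}{\sin(\beta+w)\,\sin\omega w}.
\end{equation}
Let $A=-(\log x)'$ and $B=(\log y)'$. For $u\in(0,\alpha)$, let $(\xi,\eta)$ be the point for which the function
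\[
S(w)=\xi\log x(w)+\eta\log y(w)-F(w)
\]
satisfies $S'(u)=S''(u)=0$. As $u$ varies, $(\xi,\eta)$ traces the southeast arc of the curve of \cite{CP10}. With all functions evaluated at $u$, set
\begin{equation}\label{eq:constants}
\kappa=\Bigl(\frac{2}{S'''}\Bigr)^{1/3},\qquad
\mu=\frac{B-A}{A+B},\qquad
\mathfrak h=\frac{2}{\kappa(A+B)},\qquad
\mathfrak t=\frac{2(A+B)}{\kappa^2(A'B-AB')}.
\end{equation}
Lemma \ref{lem:curve} shows that $(\xi,\eta)$ is well defined and that $\kappa,\mathfrak h,\mathfrak t>0$.

\subsection{Main result}

Interpolate the paths linearly, and define
\begin{equation}\label{eq:scaled}
\X_k(s)=\frac{X_k\bigl(N(\xi+\eta)+\mathfrak tN^{2/3}s\bigr)-N(\xi-\eta)-\mu\,\mathfrak tN^{2/3}s}{\mathfrak hN^{1/3}} .
\end{equation}
Let $\A_1>\A_2>\ldots$ be the stationary Airy line ensemble \cite{CH14}.

\begin{maintheorem}\label{thm:main}
Let $a,b,c>0$ with $|\Delta|<1$, and let $u\in(0,\alpha)$. As $N\to\infty$,
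\[
\bigl(\X_k(s)\bigr)_{k\ge1,\,s\in\R}\ \longrightarrow\ \bigl(\A_k(s)-s^2\bigr)_{k\ge1,\,s\in\R}
\]
in distribution, in the topology of uniform convergence on compact sets.
\end{maintheorem}

\begin{maincor}\label{cor:main}
The limit law of $\X_1(0)$ is the GUE Tracy--Widom distribution. With the constants taken at $u=\alpha/2$, the limit law of
\[
\frac{\max_nX_1(n)-N(\xi-\eta)}{2^{-2/3}\,\mathfrak h\,N^{1/3}}
\]
is the GOE Tracy--Widom distribution.
\end{maincor}

The new case is $c<\max(a,b)$. It includes all weights with $\frac12<\Delta<1$, and a part of the weights for every $0<\Delta\le\frac12$. Since $\Delta\le-1$ forces $c\ge a+b$, Theorem \ref{thm:main} and \cite{Arc26} together cover all $\Delta<1$.

For $\alpha=\beta=\pi/4$ and $u=\alpha/2$ we get $\xi-\eta=2^{-1/2}$, $\mathfrak h=2^{-5/6}$, and $\mathfrak t=2^{-1/6}$, as in \cite{Joh05}. For $\alpha=\beta=\pi/3$ and $u=\alpha/2$ we get $\xi-\eta=\sqrt3-1$ and $2^{-2/3}\mathfrak h=3^{-1/6}/2$, as in \cite{ACJ23}.

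\subsection{Remark. Monotonicity}

For $c\ge\max(a,b)$ the height function satisfies the FKG lattice condition, so moving a boundary moves all paths in the same direction. Couplings of this kind underlie the usual tightness arguments for line ensembles \cite{CH14}. For $c<\max(a,b)$ the condition fails. For example, if $a=b=1$ and $c<1$, two paths gain a factor $c^{-2}$ each time they touch. A weak form of monotonicity was used in \cite{CD18}, \cite{ACH24} for Hall--Littlewood line ensembles, but there the interaction weights are bounded by one.

\subsection{Idea of proof of Theorem \ref{thm:main}}

Petrov and Saenz \cite{PS19} interchange neighboring spectral parameters of a Gibbs measure on interlacing arrays by Markov maps, which are motivated by the bijectivization of the Yang--Baxter equation \cite{BP19}. They compose these maps so that one parameter travels through the entire array. The composition preserves the class of Gibbs measures, so it can be iterated, and it acts in a simple way on the particles at the edge. We apply this idea to the six-vertex model.

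Our map, the \emph{sweep}, moves an extra line with a spectral parameter $w$ from the southwest boundary to the northeast one. It turns the paths $X_k$ into new paths $Y_k$ with $Y_1\ge X_1\ge Y_2\ge X_2\ge\ldots$. Given $X$, each $Y_k$ is a random walk with drift determined by $w$, except when it touches a neighbor. Given $Y$, the same holds for $X_k$ in reverse time. Such walks may stick to their neighbors, but we show that they obey Brownian-scale bounds however the neighbors behave.

The law of the point where $Y_1$ leaves the square is given by the Izergin--Korepin determinant, and this locates $X_1$ up to $O(N^{1/3})$. Iterating the sweep gives tightness of all $\X_k$, and shows that in the limit only finitely many paths can pass through one point. A finite group of paths is a Markov process which is killed with positive probability at each contact, so contacts disappear in the limit. This yields the Brownian Gibbs property, and we conclude by the characterization theorem of \cite{AH23}.

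Several ingredients have precedents. Walks confined by an interlacing family appear in \cite{War07} and \cite{BF14}, and bijectivization was applied to the stochastic six-vertex model in \cite{NP22}. The escape of $Y_1$ along a tangent line is a dynamical form of the tangent method \cite{CS16}. Our use of exponential moments follows the approach of \cite{Rai00}, \cite{EJS20} to last passage percolation.

\subsection*{Outline}

Section \ref{sec:walks} introduces the random walks and the scaling. Section \ref{sec:maps} constructs the sweep, and Section \ref{sec:action} computes its action on the domain wall measure. Section \ref{sec:confined} contains two estimates for confined walks. Tightness is proved in Section \ref{sec:tight}, and Theorem \ref{thm:main} in Section \ref{sec:limit}. Section \ref{sec:open} lists open questions.

Throughout, $C$ denotes positive constants which may change from line to line. Estimates of probabilities are claimed for $N$ large enough, depending on all other parameters.

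\section{Free walks}\label{sec:walks}

\subsection{Definition}

We write $+$ for a step to the right and $-$ for a step up, according to the change of $i-j$. Set $z_w(+)=x(w)$, $z_w(-)=y(w)$, $e_w(+)=\sin(\beta+w)$, and $e_w(-)=\sin(\alpha+\beta-w)$.

\begin{definition}
The \emph{free $w$-walk} is the path whose steps form a Markov chain with transition matrix
\begin{equation}\label{eq:P}
P_w(\sigma,\sigma')=z_w(\sigma')\,\frac{e_w(\sigma')}{e_w(\sigma)}\times
\begin{cases}b/a,&\sigma=\sigma',\\ c/a,&\sigma\ne\sigma'.\end{cases}
\end{equation}
\end{definition}

Apply the identity
\begin{equation}\label{eq:ptolemy}
\sin(\theta_1+\theta_2)\sin(\theta_1+\theta_3)=\sin\theta_1\sin(\theta_1+\theta_2+\theta_3)+\sin\theta_2\sin\theta_3
\end{equation}
to the three angles $w,\alpha-w,\beta$. The choices $\theta_1=w$ and $\theta_1=\alpha-w$ show that $P_w$ is stochastic. The choice $\theta_1=\beta$ gives
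\begin{equation}\label{eq:kill}
x(w)\,y(w)<1.
\end{equation}
The mean step of the walk is $\mu(w)=(B(w)-A(w))/(A(w)+B(w))$. Exchanging $+$ and $-$ replaces $w$ by $\alpha-w$.

We use the following classical properties of additive functionals of a finite Markov chain with positive transition matrix: the invariance principle for walks and for bridges, the local limit theorem with its Gaussian upper bound, and the fact that two independent copies of the walk with the same parity meet almost surely.

Let $\Phi_w(i,j)=i\log x(w)+j\log y(w)-NF(w)$. For a path which arrives at $(i,j)$ by a step $\sigma$, put
\begin{equation}\label{eq:M}
M=M^{w,w'}=\exp\bigl(\Phi_{w'}(i,j)-\Phi_w(i,j)\bigr)\,\frac{e_{w'}(\sigma)}{e_w(\sigma)} .
\end{equation}
Up to a constant, this is the likelihood ratio of the $w'$-walk to the $w$-walk, so it is a martingale for the latter. Let $w'<w$. Then $M$ increases with $i-j$ when the time and $\sigma$ are fixed. Moreover, from any vertex the step $+$ leads to a larger value of $M$ than the step $-$, because $\sin(\alpha-w)/\sin w$ is decreasing.

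\subsection{Scaling}

\begin{lemma}\label{lem:curve}
For every $u\in(0,\alpha)$ we have $A'B-AB'>0$, $(\xi,\eta)\in(0,1)^2$, and $S'''(u)>0$.
\end{lemma}
\begin{proof}
For $0<\theta,\theta'<\pi$ we have $\cot\theta-\cot\theta'=\int_\R\frac{e^{-\theta v}-e^{-\theta'v}}{1-e^{-\pi v}}\,dv$. Put
\[
k(v)=\frac{1-e^{-(\pi-\alpha-\beta)v}}{1-e^{-\pi v}}>0,\qquad \zeta=e^{-\beta v},\qquad
\psi(\zeta)=\frac{1-\zeta}{1-\zeta^{q}},\qquad q=\frac{\alpha+\beta}{\beta}>1 .
\]
Differentiating \eqref{eq:xyF}, we obtain $B(w)=\int e^{-wv}k(v)\,dv$, $A(w)=\int e^{-wv}k(v)\,\zeta\,dv$, and
\begin{equation}\label{eq:Sprime}
S'(w)=\int_\R e^{-wv}k(v)\,\bigl[\psi(\zeta)-(1-\eta)+(1-\xi)\zeta\bigr]\,dv .
\end{equation}
The derivative of $A/B$ is the covariance of $-v$ and $e^{-\beta v}$ under a probability measure with a density, so it is positive. In particular, the linear system defining $(\xi,\eta)$ has a unique solution. Next,
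\[
\psi''(\zeta)=\frac{q\zeta^{q-2}(1+\zeta)(1+\zeta^q)}{(1-\zeta^q)^3}\,\bigl(q\tanh r-\tanh qr\bigr),\qquad \zeta=e^{-2r},
\]
so $\psi$ is strictly convex. Also $\psi(0)=1$, $\psi'(0)=-1$, and $\psi(\infty)=0$.

The equations $S'(u)=S''(u)=0$ say that the bracket in \eqref{eq:Sprime} is orthogonal to $1$ and $v$ with respect to $e^{-uv}k(v)\,dv$. Hence it changes sign at least twice. By convexity it does so exactly twice, at some $v_1<v_2$, and is negative between these points. Thus the line $(1-\eta)-(1-\xi)\zeta$ is a secant of the graph of $\psi$, which gives $(\xi,\eta)\in(0,1)^2$. Finally, $S'''(u)$ is the integral of the bracket multiplied by $(v-v_1)(v-v_2)$, which is positive.
\end{proof}

Fix $u$. Give a point $(i,j)$ the scaled coordinates $(s,h)$ as in \eqref{eq:scaled}, and denote scaled paths by calligraphic letters. For $\lambda\in\R$ let
\[
w_\lambda=u-\kappa\lambda N^{-1/3},\qquad \ell_\lambda(s)=2\lambda s+\lambda^2 .
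\]
The line $\ell_\lambda$ is tangent to the parabola $-s^2$ at $s=-\lambda$. Taylor expansion in $w$ and \eqref{eq:constants} give
\begin{equation}\label{eq:taylor}
\Phi_{w_\lambda}-\Phi_u=(\lambda+o(1))\,h-(\lambda^2+o(1))\,s-\lambda^3/3+o(1).
\end{equation}
Both sides are affine in $(s,h)$, and the $o(1)$ terms do not depend on $(s,h)$. By \eqref{eq:M} and \eqref{eq:taylor}, the scaled free $w_\lambda$-walk converges to Brownian motion with drift $2\lambda$ and variance $2$.

The reflection $(i,j)\mapsto(N+1-j,N+1-i)$ preserves the domain wall measure and reverses time. Since $x(\alpha-w)=y(w)$ and $F(w)+F(\alpha-w)=\log x(w)y(w)$, it corresponds to replacing $u$ by $\alpha-u$ and $s$ by $-s$.

\section{Markov maps}\label{sec:maps}

\subsection{Gibbs measures}

Consider a rectangle with $N$ rows and $N'\ge N$ columns. Paths enter each row from the left and may leave through the top or the right side. Label each face by its southwest corner $(i,j)$, where $0\le i\le N'$ and $0\le j\le N$. A configuration is encoded by its \emph{height function} $H$ on the faces. It satisfies $H(i,0)=0$ and $H(0,j)=j$, and when we cross an edge upwards or to the left, it increases by the number of paths on this edge. Let $\wt_v(H)$ be the weight of a vertex $v$, and let $\partial$ be the set of faces with $i=N'$ or $j=N$.

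A \emph{Gibbs measure} is a probability measure of the form $\Psi(H|_\partial)\prod_v\wt_v(H)$. The domain wall measure, extended by $N'-N$ empty columns, is an example.

\subsection{One vertex}

Fix $w\in(0,\alpha)$. Let $H,H'$ be integer functions on the two faces adjacent to an edge $e$, and let $\epsilon,\epsilon'$ be their increments across $e$ (upwards or to the left). Set $\rho_e=0$ unless $\epsilon$, $\epsilon'$, and both values of $d=H'-H$ belong to $\{0,1\}$. If they do, let
\[
\begin{array}{c|ccc}
\rho_e&\ \epsilon\ne\epsilon'\ &\ \epsilon=\epsilon'=d\ &\ \epsilon=\epsilon'\ne d\ \\ \hline
e\text{ horizontal}&c&\sin w&\sin(\alpha+\beta-w)\\
e\text{ vertical}&c&\sin(\beta+w)&\sin(\alpha-w)
\end{array}
\]
This is the weight of a crossing of $e$ with an auxiliary line. Denote the four faces around a vertex $v$ by $\SW,\NW,\SE,\NE$. The next lemma is the Yang--Baxter equation.

\begin{lemma}\label{lem:YB}
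Fix $H'$ on $\SW,\NW,\SE$ and $H$ on $\NW,\SE,\NE$. Then
\begin{equation}\label{eq:YB}
\sum_{H(\SW)}\wt_v(H)\,\rho_{\mathrm{left}}\,\rho_{\mathrm{bottom}}
=\sum_{H'(\NE)}\wt_v(H')\,\rho_{\mathrm{right}}\,\rho_{\mathrm{top}},
\end{equation}
where the subscripts refer to the four edges at $v$.
\end{lemma}
\begin{proof}
Place the eight numbers $2H+i-j$ and $2H'+i-j-1$ at the corners of a cube. A term is nonzero exactly when its adjacent corners differ by $\pm1$. Each factor belongs to a side of the cube containing the summed corner. It equals $\sin\theta$ if the summed corner differs from the opposite corner of this side, $\sin(\alpha+\beta-\theta)$ if the other two corners differ, and $c$ otherwise. Here $\theta=\beta$ for the vertex, $\theta=w$ for a horizontal edge, and $\theta=\alpha-w$ for a vertical edge.

The six fixed corners form a hexagon. Up to symmetries, there are three cases. For the values $(0,1,0,1,0,1)$ both sums equal $c^3+\sin\beta\sin w\sin(\alpha-w)$. For $(0,1,2,3,2,1)$ both consist of the same single term. For $(0,1,0,1,0,-1)$ we get \eqref{eq:ptolemy} multiplied by $c$.
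\end{proof}

\subsection{The sweep}

\begin{definition}
The \emph{sweep} $\mathbb S_w$ is the following Markov map $H\mapsto H'$. Set $H'=H$ on the faces with $i=0$ or $j=0$. Process the vertices in increasing order of $i+j$. At each vertex choose $H'(\NE)$, using fresh randomness, with probabilities proportional to the terms on the right-hand side of \eqref{eq:YB}.
\end{definition}

By induction, the left-hand side of \eqref{eq:YB} contains a positive term at every step, so the map is well defined. The restriction of $H'$ to the first $N$ columns depends only on the restriction of $H$.

\begin{proposition}\label{prop:gibbs}
Let $H$ be distributed according to a Gibbs measure. Then the law of the pair $(H',H|_\partial)$ is proportional to
\begin{equation}\label{eq:final}
\Psi(H|_\partial)\prod_v\wt_v(H')\prod_e\rho_e,
\end{equation}
where $e$ runs over the top and right boundary edges. In particular, the law of $H'$ is Gibbs. Given this pair, $H$ is obtained by processing the vertices in the reverse order and choosing $H(\SW)$ with probabilities proportional to the terms on the left-hand side of \eqref{eq:YB}.
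\end{proposition}
\begin{proof}
When a vertex is processed, discard the value $H(\SW)$. The retained values of $H$ and $H'$ form a Markov chain. We claim that at every stage their law is proportional to
\[
\Psi(H|_\partial)\prod_{v\text{ processed}}\wt_v(H')\prod_{v\text{ not processed}}\wt_v(H)\prod_{e\in\text{cut}}\rho_e .
\]
The cut consists of the edges which come from a processed vertex or from the left or bottom boundary, and do not enter a processed vertex. In this formula $H$ is only constrained by the weights and by $H(0,N)=N$, $H(N',0)=0$.

Initially the factors $\rho_e$ force $H=H'$ on the left and bottom faces, and their product is constant. So the claim holds. When $v$ is processed, the discarded value enters only the three factors on the left-hand side of \eqref{eq:YB}. Summing over it and sampling $H'(\NE)$ replaces them by the three factors on the right-hand side. This proves the claim. The same computation gives the conditional law of the discarded value, and hence the time reversal of the chain.
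\end{proof}

\subsection{Action on paths}

From now on $N'=2N$. Then in the time intervals considered below no path leaves the rectangle.

\begin{definition}\label{def:confined}
Let $f\le g$ be nonrandom paths with steps $\pm1$ (we allow $f\equiv-\infty$ and $g\equiv+\infty$). An adapted path $Z$ with $f\le Z\le g$ is a \emph{confined $w$-walk} with \emph{floor} $f$ and \emph{ceiling} $g$ if at each time, conditionally on the past:
\begin{itemize}
\item if $f<Z<g$, the next step is that of the free $w$-walk;
\item if $Z<g$, the step $+$ has probability at least $p$;
\item if $Z>f$, the step $-$ has probability at least $p$.
\end{itemize}
Here $p>0$ is a constant which is uniform for $w$ in compact subsets of $(0,\alpha)$.
\end{definition}

\begin{proposition}\label{prop:paths}
Let $X_k$ be the paths of a Gibbs measure, and $Y_k$ their images under $\mathbb S_w$. Put $X_0=+\infty$.
\begin{enumerate}
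\item Given $X$, the path $Y_k$ is a confined $w$-walk with floor $X_k$ and ceiling $X_{k-1}$.
\item Given $Y$, the path $X_k$ read backwards in time is a confined $(\alpha-w)$-walk with floor $Y_{k+1}$ and ceiling $Y_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
The interlacing $Y_{k+1}\le X_k\le Y_k$ is equivalent to $H'-H\in\{0,1\}$. Suppose $Y_k$ is at the vertex $v$. If $Y_{k+1}$ is also there, then $Y_k$ is on its floor and makes the step $+$. If $Y_{k-1}$ is there, then $Y_k$ is on its ceiling and makes the step $-$. Both agree with Definition \ref{def:confined}.

Otherwise $H'(\SE)=k-1$ and $H'(\NW)=k$. The steps $+$ and $-$ correspond to $H'(\NE)=k$ and $H'(\NE)=k-1$, respectively. We have $k-2\le H(\SE)\le H(\NE)\le H(\NW)\le k$. If $Y_k<X_{k-1}$, then $H(\SE)\ge k-1$, so the step $+$ has positive weight. If $Y_k>X_k$, then $H(\NW)\le k-1$, so the step $-$ has positive weight. There are finitely many local configurations, which gives $p$. If both inequalities hold, the two terms in \eqref{eq:YB} equal $\wt_v(H')\,c\sin(\alpha-w)$ and $\wt_v(H')\,c\sin w$. They are proportional to the entries of \eqref{eq:P}. This proves (1).

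Rotation by $180^\circ$ together with $(H',H)\mapsto(-H,-H')$ preserves all weights and exchanges the two sides of \eqref{eq:YB}. It also exchanges $+$ and $-$. So (2) follows from the last part of Proposition \ref{prop:gibbs} by the same argument.
\end{proof}

\section{Action on the domain wall measure}\label{sec:action}

\subsection{Orthogonal polynomials}

Let $\gamma=(\alpha+\beta)/2$ and $t=(\beta-\alpha)/2$. For $|\tau|<\gamma$ we have \cite{ZJ00}
\[
\phi(\tau):=\frac{\sin2\gamma}{\sin(\gamma-\tau)\sin(\gamma+\tau)}=\int_\R m_\tau(dz),\qquad
m_\tau(dz)=e^{\tau z}\,\frac{\sinh((\pi/2-\gamma)z)}{\sinh(\pi z/2)}\,dz .
\]
Let $\pi_k(z;\tau)$ be the monic orthogonal polynomials for $m_\tau$, with squared norms $h_k(\tau)$, and let $R_k=h_k/h_{k-1}$. We need the following consequence of \cite[Theorem 1.1]{BF06}: for some $\delta>0$,
\begin{equation}\label{eq:BF}
R_k(\tau)=\frac{k^2\omega^2}{\cos^2\omega\tau}\,\bigl(1+\varepsilon_k(\tau)\bigr),\qquad \varepsilon_k(\tau)=O(k^{-1-\delta}),
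\end{equation}
uniformly for $\tau$ in compact subsets of $(-\gamma,\gamma)$. Define
\[
q_k(w)=h_k(t)^{-1/2}\int\pi_k(z;t)\,e^{wz}\,m_t(dz),\qquad \mathsf r(w)=\frac{\sin\omega w}{\sin\omega(\alpha-w)} .
\]
The function $\mathsf r$ has positive derivative on $(0,\alpha)$, and $\mathsf r(w)\mathsf r(\alpha-w)=1$.

\begin{lemma}\label{lem:q}
As $k\to\infty$, $q_k(w)\,\mathsf r(w)^{-k}$ converges locally uniformly on $(0,\alpha)$ to a positive continuous function. If $w,v>0$ and $w+v<\alpha$, then $\sum_{k\ge0}q_k(w)q_k(v)=\phi(t+w+v)$.
\end{lemma}
\begin{proof}
Differentiating the orthogonality relations gives $\partial_\tau\pi_k=-R_k\pi_{k-1}$. For $k\ge1$ the integral $\int\pi_k(z;\tau)\,m_{t+w}(dz)$ vanishes at $\tau=t+w$. By induction,
\[
h_k(t)^{1/2}q_k(w)=\phi(t+w)\int_{t<\tau_k<\ldots<\tau_1<t+w}\ \prod_{l=1}^kR_l(\tau_l)\,d\tau_l .
\]
By \eqref{eq:BF}, the integral equals
\[
k!\,\omega^k\bigl(\tan\omega(t+w)-\tan\omega t\bigr)^k\ \E\prod_{l\le k}\bigl(1+\varepsilon_l(\tau_l)\bigr),
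\]
where $\tau_1>\ldots>\tau_k$ are the order statistics of a sample from the density proportional to $\cos^{-2}\omega\tau$ on $[t,t+w]$. For fixed $l$ we have $\tau_l\to t+w$, so the expectation converges to $\prod_{l\ge1}(1+\varepsilon_l(t+w))>0$. Divide by $h_k(t)^{1/2}=\bigl(h_0\prod_{l\le k}R_l(t)\bigr)^{1/2}$ and use $\cos\omega t\,(\tan\omega(t+w)-\tan\omega t)=\mathsf r(w)$. This gives the first claim.

By the Christoffel--Darboux formula,
\[
(\partial_w-\partial_v)\sum_{k<n}q_k(w)q_k(v)=R_n(t)^{1/2}\bigl(q_n(w)q_{n-1}(v)-q_{n-1}(w)q_n(v)\bigr).
\]
For $w+v<\alpha$ we have $\mathsf r(w)\mathsf r(v)<1$, so the right-hand side tends to zero locally uniformly. Hence the infinite sum depends only on $w+v$. For $w=v<\alpha/2$ it is given by Parseval's identity, since polynomials are dense in $L^2(m_t)$.
\end{proof}

\subsection{The outer path after the sweep}

\begin{theorem}\label{thm:moment}
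Let $\lambda\ne\lambda'$, $w=w_\lambda$, and $w'=w_{\lambda'}$. Apply $\mathbb S_w$ to the domain wall measure, and let $M_{\mathrm{end}}$ be the value of $M^{w,w'}$ on the path $Y_1$ at time $2N+1$. Then $\E M_{\mathrm{end}}\to1$ as $N\to\infty$.
\end{theorem}
\begin{proof}
Let $K$ be the row in which $Y_1$ passes to column $N+1$, with $K=N+1$ if $Y_1$ leaves through the top of column $N$. After passing to column $N+1$ the path is free. By optional stopping,
\begin{equation}\label{eq:stop}
\E M_{\mathrm{end}}=(1+o(1))\,e^{N(F(w)-F(w'))}\Bigl(\frac{x(w')}{x(w)}\Bigr)^N\ \E\Bigl(\frac{y(w')}{y(w)}\Bigr)^K .
\end{equation}

Consider the domain wall model of size $N+1$ in which $(\alpha,\beta)$ in \eqref{eq:abc} is replaced by $(\alpha-w,\beta+w)$ in the top row, by $(\alpha-v,\beta+v)$ in the right column, and by $(\alpha-w-v,\beta+w+v)$ at their common vertex. Let $\mathsf Z(w,v)$ be its partition function, and $\mathsf Z_N$ that of the homogeneous model of size $N$.

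For $v=\alpha-w$ the corner vertex, which is always of type $b$ or $c$, has weight $\sin(\alpha+\beta)$ in both cases. The other weights in the top row and the right column are the factors $\rho_e$ in \eqref{eq:final}, taken with $N'=N$. So the law of $Y$ in the $N\times N$ square is the restriction of this model. If $K\le N$, the right column contains $K-1$ vertices of type $a$, one of type $c$, and $N+1-K$ of type $b$. If $K=N+1$, it contains $N$ vertices of type $a$ and one of type $c$. Therefore,
\begin{equation}\label{eq:tilt}
\frac{\mathsf Z(w,\alpha-w')}{\mathsf Z(w,\alpha-w)}=(1+o(1))\Bigl(\frac{\sin(\alpha+\beta-w')}{\sin(\alpha+\beta-w)}\Bigr)^N\ \E\Bigl(\frac{y(w')}{y(w)}\Bigr)^K .
\end{equation}

The Izergin--Korepin formula \cite{Ize87} states that if the vertex $(i,j)$ has parameters $(\alpha-w_j-v_i,\beta+w_j+v_i)$, then the partition function is
\[
\frac{\prod_{i,j}\sin(\alpha-w_j-v_i)\sin(\beta+w_j+v_i)}{\prod_{i<j}\sin(w_j-w_i)\sin(v_j-v_i)}\ \det\bigl[\phi(t+w_j+v_i)\bigr].
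\]
Send all parameters except the last $w_j$ and the last $v_i$ to zero. The determinant becomes a bordered Hankel determinant of the moments of $m_t$. Taking the Schur complement, we get
\begin{gather*}
\mathsf Z(w,v)=c\,\mathsf Z_N\Bigl(\frac{\sin(\alpha-w)\sin(\beta+w)\sin(\alpha-v)\sin(\beta+v)}{\sin w\,\sin v}\Bigr)^N\,Q(w,v),\\
Q(w,v)=1-\frac{\sum_{k<N}q_k(w)q_k(v)}{\phi(t+w+v)} .
\end{gather*}
Since $\phi$ has a pole at $t+\alpha=\gamma$, we have $Q(w,\alpha-w)=1$.

Let $\varrho=\mathsf r(w)/\mathsf r(w')$, so that $|1-\varrho|$ is of order $N^{-1/3}$. By Lemma \ref{lem:q}, $q_k(w)q_k(\alpha-w')=(C_*+o(1))\varrho^k$ as $k,N\to\infty$, where $C_*>0$. If $w'>w$, the second part of the lemma gives $Q(w,\alpha-w')=(1+o(1))\varrho^N$, and also
\[
1/\phi(\gamma+w-w')=(1+o(1))(1-\varrho)/C_* .
\]
Both sides of the last relation are asymptotically linear in $w'-w$, so it also holds for $w'<w$. In that case $Q(w,\alpha-w')=1+(1+o(1))(\varrho^N-1)$, which is again $(1+o(1))\varrho^N$. Substituting into \eqref{eq:tilt} and \eqref{eq:stop}, we see that all $N$-th powers cancel by the definition \eqref{eq:xyF} of $F$.
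\end{proof}

\section{Confined walks}\label{sec:confined}

In this section $Z$ is a confined $w$-walk on the time interval $\{0,\ldots,n\}$. The constants do not depend on $n$, the floor, or the ceiling, and are uniform for $w$ in compact sets. Both lemmas use that the floor does not react to the walk, which lets us work with its future maximum.

\subsection{Displacement}

Write $\tilde Z(k)=Z(k)-\mu(w)k$, and similarly for $f$ and $g$.

\begin{lemma}\label{lem:fall}
For all $r>0$, $\Prob\bigl(\tilde Z(n)<\min(\tilde Z(0),\min\tilde g)-r\sqrt n\,\bigr)\le Ce^{-r/C}$.
\end{lemma}
\begin{proof}
Let $\sigma_k$ be the step leading to $Z(k)$, and put
\[
V(k)=\tilde Z(k)+\nu\sigma_k,\qquad 1+\nu=\bigl(P_w(+,-)+P_w(-,+)\bigr)^{-1}.
\]
The increments of $V$ are bounded, and have conditional mean zero at free steps. As $1+\nu>0$, a step $+$ always increases $V$ by at least $1/C$.

Let $\chi(k)=\tilde f(k)+1-\mu(w)+\nu$. This is the value of $V(k+1)$ after a step $+$ from $f(k)$. Thus a step $+$ always gives $V(k+1)\ge\chi(k)$, and $V(k)\ge\chi(k)$ implies $Z(k)>f(k)$. The future maximum $\bar\chi(k)=\max_{k\le l\le n}\chi(l)$ can decrease only at times when $\bar\chi(k)=\chi(k)$, and by at most $2$.

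Let $L=\min(\tilde Z(0),\min\tilde g)-|\nu|-1$, so that $V(k)\le L$ implies $Z(k)<g(k)$. Let $L'=L-C_1\sqrt n$ with a large constant $C_1$. Call a time $k<n$ \emph{bad} if $V(k)<\chi(k)=\bar\chi(k)\le L'$.

After a bad time $k$, as long as $V$ lies in $[\chi(k),L]$, the steps are free and there are no bad times. With probability at least $p^2$, two steps $+$ bring $V$ into $[\chi(k)+1/C,\chi(k)+C]$. By optional stopping, the free walk then reaches $\chi(k)+C_1\sqrt n/2$ before falling below $\chi(k)$ with probability at least $1/(C\sqrt n)$. By Doob's inequality, it then stays in $[\chi(k),L]$ for $n$ more steps with probability at least $1/2$. So each bad time is the last one with conditional probability at least $1/(C\sqrt n)$. The number $\mathcal N$ of bad times therefore satisfies $\Prob(\mathcal N>r\sqrt n)\le Ce^{-r/C}$.

Now let $U=\max(V,\bar\chi)$, and consider a time $k$ with $U(k)\le L'$. If $V(k)\ge\bar\chi(k)$, the step is free, and the increment of $U$ is at least that of $V$. If $V(k)<\bar\chi(k)$, then $U$ does not decrease unless $k$ is bad, and in that case it decreases by at most $2$. The increments of $V$ at the times with $\bar\chi(k)\le V(k)\le L'$ add up to a martingale $m$ with bounded increments. Since $U(0)>L'$, starting from the last time when $U>L'$ we get
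\[
\tilde Z(n)+C\ge U(n)\ge L'-C-2\max|m|-2\mathcal N .
\]
The maximal Azuma inequality completes the proof.
\end{proof}

\begin{corollary}\label{cor:fall}
Let $\mathcal Z$ be any of the scaled forward or backward walks given by Proposition \ref{prop:paths} for the sweep $\mathbb S_{w_\lambda}$, with scaled floor $f$ and ceiling $g$. Denote the subtraction of $\ell_\lambda$ by a hat. Let $J$ be a bounded interval, and $J_s$ the part of $J$ which the walk visits from time $s$ on. Then simultaneously for all $s\in J$,
\begin{align}
\min_{J_s}\hat{\mathcal Z}&\ge\min\bigl(\hat{\mathcal Z}(s),\,\min_{J_s}\hat g\bigr)-\Theta\sqrt{|J|},\label{eq:low}\\
\max_{J_s}\hat{\mathcal Z}&\le\max\bigl(\hat{\mathcal Z}(s),\,\max_{J_s}\hat f\bigr)+\Theta\sqrt{|J|},\label{eq:high}
\end{align}
where $\Prob(\Theta>r)\le Ce^{-r/C}$, and $C$ does not depend on $\lambda$, $J$, or the walk.
\end{corollary}
\begin{proof}
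In lattice units put $U(k)=\min\bigl(\tilde Z(k),\min_{k\le l\le n}\tilde g(l)\bigr)$. By Lemma \ref{lem:fall}, for $k<l$ we have $U(l)\ge U(k)-r\sqrt{l-k}$ outside an event of probability $Ce^{-r/C}$. Apply this to all dyadic intervals of each length $2^i\le n$, with $r+2C\log(n/2^i)$ in place of $r$. Every interval is a disjoint union of dyadic ones, at most two of each length. Hence $\max_{k\le l}(U(k)-U(l))\le C(r+1)\sqrt n$ outside an event of probability $Ce^{-r/C}$. After scaling, this is \eqref{eq:low}. Replacing $Z$ by $-Z$ gives \eqref{eq:high}.
\end{proof}

\subsection{Escape from the floor}

Let $w'<w$, and let $M_k$ be the value of \eqref{eq:M} on $Z$ at time $k$. Now let $\chi(k)$ be the value of $M_{k+1}$ after a step $+$ from $f(k)$, and $\bar\chi(k)=\max_{k\le l\le n}\chi(l)$.

\begin{lemma}\label{lem:escape}
Let $\tau\le n$ be a stopping time such that $Z(k)<g(k)$ for $k<\tau$. Then
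\begin{equation}\label{eq:escape}
\E\bigl(M_\tau-\bar\chi(\tau)\bigr)^+\ge p\,\E\bigl(\bar\chi(0)-\bar\chi(\tau)\bigr),
\qquad\text{and so}\qquad
\E\max\bigl(M_\tau,\bar\chi(\tau)\bigr)\ge p\,\bar\chi(0).
\end{equation}
\end{lemma}
\begin{proof}
For $k<\tau$, write
\[
\bigl(M_{k+1}-\bar\chi(k+1)\bigr)^+\ge\bigl(M_{k+1}-\bar\chi(k)\bigr)^++\bigl(\bar\chi(k)-\bar\chi(k+1)\bigr)\mathbf 1_{M_{k+1}\ge\bar\chi(k)} .
\]
The conditional mean of the first term on the right is at least $(M_k-\bar\chi(k))^+$. For a free step this is Jensen's inequality, and if $Z(k)=f(k)$, then $M_k\le\chi(k)$ and there is nothing to prove. The second term matters only when $\bar\chi(k)=\chi(k)$. In this case the step $+$, which has probability at least $p$, makes the indicator equal to one. It remains to sum over $k<\tau$.
\end{proof}

We apply this lemma to scaled walks, with time $s$ measured in the direction of the walk. If the drift is $2\lambda$ and $\lambda'>\lambda$, then by \eqref{eq:taylor}, on bounded sets $M$ is proportional to
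\begin{equation}\label{eq:Mscaled}
\exp\bigl((\lambda'-\lambda)h-(\lambda'^2-\lambda^2)s+o(1)\bigr),
\end{equation}
and $\chi$ is $1+o(1)$ times the value of $M$ on the floor. For backward walks we use \eqref{eq:taylor} with $\alpha-u$ in place of $u$.

\section{Tightness}\label{sec:tight}

\subsection{The outer path}

\begin{proposition}\label{prop:upper}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that for each $\lambda\in\R$, with probability at least $1-\varepsilon$,
\begin{equation}\label{eq:tent}
\X_1(s)\le\ell_\lambda(s)+C_\varepsilon-4|s+\lambda|\qquad\text{along the whole path.}
\end{equation}
Moreover, $\limsup_N\E\min(e^{\theta\X_1(0)},r)\le p^{-1}e^{\theta^3/12}$ for all $\theta,r>0$.
\end{proposition}
\begin{proof}
Take $w=w_{\lambda-\theta/2}$ and $w'=w_{\lambda+\theta/2}$. Given $X$, apply Lemma \ref{lem:escape} to $Y_1$ from time $2$ to time $\tau=2N+1$. At the final time $\bar\chi\le(1+o(1))M_{\mathrm{end}}$. So Theorem \ref{thm:moment} and \eqref{eq:taylor} give
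\[
\E\max_s\exp\bigl((\theta+o(1))\X_1(s)-(2\lambda\theta+o(1))s-\theta\lambda^2\bigr)\le(p^{-1}+o(1))\,e^{\theta^3/12}.
\]
For $\lambda=0$ this implies the second claim. For the first one, use Markov's inequality with $\theta=1$ and $\lambda\pm3$ in place of $\lambda$, and note that $\ell_{\lambda\pm3}(s)=\ell_\lambda(s)\pm6(s+\lambda)+9$.
\end{proof}

For $\lambda\in\R$ and $0<\theta\le1$, let $\mathcal W$ be a scaled walk, independent of $X$, which starts at lattice time $2$ with the incoming step $+$. It is a free $w_\lambda$-walk before the scaled time $-\lambda$ and a free $w_{\lambda-\theta}$-walk after it. Translate it vertically so that $\mathcal W(-\lambda)=-\lambda^2+o(1)$. By the Azuma inequality, with probability at least $1-\varepsilon$,
\begin{equation}\label{eq:Wbound}
\mathcal W(s)\ge\ell_\lambda(s)-C_\varepsilon-3|s+\lambda|\qquad\text{for all }s.
\end{equation}

\begin{proposition}\label{prop:lower}
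Let $G=\max_s(\X_1(s)-\mathcal W(s))$. Then $\limsup_N\E\min(e^{-\theta G},r)\le e^{-\theta^3/3}$ for all $r>0$.
\end{proposition}
\begin{proof}
Take $w=w_\lambda$ and $w'=w_{\lambda-\theta}$, so that $M$ decreases with the position. Generate the steps of $Y_1$ from independent uniform variables $\upsilon_n$, making the step $+$ when $\upsilon_n$ is less than its conditional probability. Use the same variables to generate a free $w$-walk $W$, translated as above. It is independent of $X$.

Let $E$ be the event that each $\lceil N^{1/4}\rceil$ consecutive variables include one which is less than $p$. At such a time both paths make the step $+$, and after that their steps agree as long as $Y_1$ does not touch $X_1$. Considering the last time when $Y_1=X_1$, we get on $E$
\[
Y_1(2N+1)\le W(2N+1)+\max_n\bigl(X_1(n)-W(n)\bigr)+O(N^{1/4}).
\]
Therefore, on $E$ the variable $M_{\mathrm{end}}$ is at least the final value of $M$ on $W$ multiplied by $\exp(-(\theta+o(1))G+o(1))$, where $G$ is computed from $W$.

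By \eqref{eq:taylor}, the value of $M$ at $(-\lambda,-\lambda^2)$ is $e^{\theta^3/3+o(1)}$. The ratio of the final value of $M$ on $W$ to this value is the density which turns $W$ into a $w'$-walk after the time $-\lambda$. Under the new measure $X$ has the same law and is independent of $W$. The event $E$ still has probability tending to one, since the conditional law of each $\upsilon_n$ changes by a factor $1+o(1)$. The claim now follows from Theorem \ref{thm:moment}.
\end{proof}

\begin{proposition}\label{prop:parabola}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that $\Prob(|\X_1(s)+s^2|\le C_\varepsilon)\ge1-\varepsilon$ for each $s\in\R$.
\end{proposition}
\begin{proof}
The upper bound is \eqref{eq:tent} with $\lambda=-s$. For the lower bound, Proposition \ref{prop:lower} with $\theta=1$ shows that $G\ge-C_\varepsilon$ with probability at least $1-\varepsilon$. Combine this with \eqref{eq:tent} and \eqref{eq:Wbound}. We find $R=R(\varepsilon)$ such that for each $\lambda$, with probability at least $1-3\varepsilon$, there is a point $s'$ with $|s'+\lambda|\le R$ and $\X_1(s')\ge\ell_\lambda(s')-R\ge-s'^2-R$.

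Use this twice, to get points $s_-\in[s-2R,s]$ and $s_+\in[s,s+2R]$. Now apply the sweep with $\lambda=-s$. We have $\hat\X_1(s_\pm)\ge-4R^2-R$. By \eqref{eq:low} for the forward walk $\Y_1\ge\X_1$, which has no ceiling, $\hat\Y_1\ge\hat\X_1(s_-)-2\Theta\sqrt R$ on $[s,s+2R]$. By \eqref{eq:low} for the backward walk $\X_1$ on $[s,s+2R]$, started at $s_+$,
\[
\X_1(s)+s^2=\hat\X_1(s)\ge-4R^2-R-2(\Theta+\Theta')\sqrt R .
\]
This gives the lower bound, after changing $\varepsilon$ by a constant factor.
\end{proof}

\subsection{Iterated sweep}

Let $T>0$ and $\lambda=2T$, so that $\ell_\lambda(s)=4Ts+4T^2$. Let $X^{(0)}=X$, and let $X^{(i)}$ be the image of $X^{(i-1)}$ under $\mathbb S_{w_\lambda}$. All these configurations are Gibbs and form a Markov chain. So Proposition \ref{prop:paths} applies to each step, and in its second part we may also condition on all later configurations. By interlacing,
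\begin{equation}\label{eq:inter}
X^{(i)}_k\ge X_k,\qquad X^{(1)}_1\ge X^{(2)}_2\ge\ldots,\qquad X_1\ge X^{(1)}_2\ge X^{(2)}_3\ge\ldots .
\end{equation}
The next statement says that $m$ sweeps lift $m$ paths away from the rest.

\begin{proposition}\label{prop:lift}
For every $\varepsilon>0$ there is $D$ such that for all $m\ge1$ and $T\ge Dm^{2/3}$ the following event $\Omega$ has probability at least $1-\varepsilon$:
\[
\max_{[-3T,-T]}\hat\X_m\ge-T^2/2,\qquad \max\X_1\le T^2/2,\qquad \min_{[-T/2,T/2]}\X^{(m)}_m\ge T^2 .
\]
\end{proposition}
\begin{proof}
The second inequality follows from \eqref{eq:tent}. Let $J=[-3T,-T]$, and let $\mathfrak e$ be the larger of the values of $\hat\X_1$ at the endpoints of $J$. Apply \eqref{eq:high} to the backward walk $\X_k$, whose floor is $\X^{(1)}_{k+1}$, and then to the forward walk $\X^{(1)}_{k+1}$, whose floor is $\X_{k+1}$. Both walks lie below $\X_1$. Hence
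\[
\max_J\hat\X_k\le\max\bigl(\mathfrak e,\max_J\hat\X_{k+1}\bigr)+(\Theta+\Theta')\sqrt{2T}.
\]
Use this for $k=1,\ldots,m-1$. The total error has mean at most $Cm\sqrt T\le CD^{-3/2}T^2$, so for large $D$ it is less than $T^2/4$ with probability close to one. By Proposition \ref{prop:parabola}, also with probability close to one, $\hat\X_1(-2T)\ge-T^2/4$ and $\mathfrak e\le-3T^2/4$. It follows that $\hat\X_m(s_0)\ge-T^2/2$ for some $s_0\in J$.

By \eqref{eq:inter}, $\hat\X^{(i)}_i(s_0)\ge-T^2/2$ for all $i\le m$. The ceiling of the forward walk $\X^{(i)}_i$ is $\X^{(i-1)}_{i-1}$, and it is absent for $i=1$. Apply \eqref{eq:low} on $[-3T,T]$ for $i=1,\ldots,m$. The total error is bounded as before, so $\hat\X^{(m)}_m\ge-T^2$ on $[s_0,T]$. Finally, $\ell_\lambda\ge2T^2$ on $[-T/2,T/2]$.
\end{proof}

\begin{proposition}\label{prop:tight}
For each $m$, the sequence $\X_m$ is tight in $C(\R)$.
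\end{proposition}
\begin{proof}
Fix a compact interval $I$ and $\varepsilon>0$. Choose $T$ as in Proposition \ref{prop:lift}, with $I\subset[-T/4,T/4]$. On an interval $J\subset[-T/2,T/2]$ of small length $\delta$, define $\mathrm{rise}(f)=\max_{s\le s'}(f(s')-f(s))$. The backward walk $\X^{(i-1)}_m$ has ceiling $\X^{(i)}_m$, so \eqref{eq:low} gives
\[
\mathrm{rise}\bigl(\hat\X^{(i-1)}_m\bigr)\le\mathrm{rise}\bigl(\hat\X^{(i)}_m\bigr)+\Theta\sqrt\delta .
\]
For $i=m$ the first term on the right may be dropped on $\Omega$, because there $\X^{(m-1)}_m\le T^2/2$ and the ceiling is at least $T^2$. So on $\Omega$, $\mathrm{rise}(\X_m)\le5T\delta+(\Theta_1+\ldots+\Theta_m)\sqrt\delta$.

Take a union bound over $O(1/\delta)$ overlapping intervals $J$. With probability at least $1-2\varepsilon$, the increments of $\X_m$ over subintervals of $I$ of length at most $\delta/2$ are bounded above by $O(\sqrt\delta\log\delta^{-1})$, where the implied constant does not depend on $\delta$ and $N$. The reflection from Section \ref{sec:walks} gives the matching lower bound. Thus $\X_m$ is asymptotically equicontinuous in probability on every compact interval. The first two inequalities in $\Omega$ bound its value at some point of $[-3T,-T]$, and tightness follows.
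\end{proof}

\subsection{Separation of paths}

From now on $\LL=(\LL_1\ge\LL_2\ge\ldots)$ is a subsequential limit of $(\X_k)_{k\ge1}$.

\begin{proposition}\label{prop:finite}
Almost surely, $\max_{[-R,R]}\LL_m\to-\infty$ as $m\to\infty$, for every $R$.
\end{proposition}
\begin{proof}
Fix $\varepsilon>0$, let $m$ be large, and take $T=Dm^{2/3}$. Put $\mathcal Z_i=\X^{(i)}_{i+1}$, so that $\X_1=\mathcal Z_0\ge\ldots\ge\mathcal Z_m\ge\X_{m+1}$. Let $\mathfrak m_i$ be the maximum of $\mathcal Z_i$ on $[-R-(m-i)C_2T^{-2},R]$, where $C_2$ is a constant chosen below. These intervals lie in $[-T/2,T/2]$, and $\mathfrak m_{i-1}\ge\mathfrak m_i$.

Condition on $X^{(i)},\ldots,X^{(m)}$, and suppose that $\mathfrak m_i\le T^2/2$ and that $\X^{(m)}_m\ge T^2$ on $[-T/2,T/2]$. We claim that $\mathfrak m_{i-1}\ge\mathfrak m_i+1/T$ with conditional probability at least $p'=pe^{-5}/2$.

Indeed, $\mathcal Z_{i-1}$ is a backward walk with drift $-4T$. Its floor is $\mathcal Z_i$, and its ceiling is at least $T^2$. Run it for the time $C_2T^{-2}$ from the point where $\mathfrak m_i$ is attained, and stop it when it reaches $\mathfrak m_i+1/T$. We may assume that the walk starts below this level and that the floor stays below it, since otherwise the claim is trivial. Take $\lambda'=3T$ in \eqref{eq:Mscaled}, and normalize $M$ to be $\exp(5T(h-\mathfrak m_i)-5T^2s+o(1))$, where $s$ is the elapsed time. Then $\bar\chi(0)\ge1-o(1)$. The quantity $\max(M_\tau,\bar\chi(\tau))$ is always at most $e^5+o(1)$, and is at most $e^{5-5C_2}+o(1)$ if the level is not reached. For large $C_2$ the claim follows from \eqref{eq:escape}.

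On $\Omega$ the assumptions of the claim hold for all $i=m,\ldots,1$. By the Azuma inequality, with probability at least $1-\varepsilon-e^{-m/C}$,
\[
\max_{[-R,R]}\X_{m+1}\le\mathfrak m_m\le\mathfrak m_0-\frac{p'm}{2T}\le\max\X_1-\frac{p'm^{1/3}}{2D}.
\]
As $\max\X_1$ is tight, the maximum of $\LL_m$ tends to $-\infty$ in probability. It is monotone in $m$, so the convergence is almost sure.
\end{proof}

\begin{proposition}\label{prop:gaps}
Almost surely, for every $k$ the set $\{s:\LL_k(s)>\LL_{k+1}(s)\}$ is open and dense.
\end{proposition}
\begin{proof}
Apply one sweep with $\lambda=0$, and rename the paths $+\infty\ge\Y_1\ge\X_1\ge\Y_2\ge\ldots$ as $\mathcal Z_0\ge\mathcal Z_1\ge\ldots$. For $l\ge1$, $\mathcal Z_l$ is a forward or backward walk with floor $\mathcal Z_{l+1}$ and ceiling $\mathcal Z_{l-1}$. By Corollary \ref{cor:fall}, the $\Y_k$ inherit equicontinuity from the $\X_k$, as in the proof of Proposition \ref{prop:tight}. So the gaps $\min(\mathcal Z_l-\mathcal Z_{l+1},1)$ are tight. We show by induction on $l$ that in a joint subsequential limit no gap vanishes on an interval. This implies the proposition.

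For $l=0$ the gap equals $1$. For the induction step it suffices to show that for each interval $J$ and each $\delta>0$,
\begin{equation}\label{eq:stick}
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\Prob\Bigl(\min_J(\mathcal Z_{l-1}-\mathcal Z_{l+1})>\delta,\ \max_J(\mathcal Z_l-\mathcal Z_{l+1})<\varepsilon\Bigr)=0 .
\end{equation}
Condition on the configuration containing the floor and the ceiling. We may assume that they are more than $\delta$ apart on $J$, that the walk starts within $\varepsilon<\delta$ of the floor, and that the oscillation of the floor on $J$ is at most a large constant $R$. Choose $\lambda'$ in \eqref{eq:Mscaled} with $\lambda'^2|J|-\lambda'R\ge1$. Then the final value of $\bar\chi$ is at most $\bar\chi(0)/2$.

Stop the walk when its distance from the floor reaches $\varepsilon$. Then $(M_\tau-\bar\chi(\tau))^+\le(e^{\lambda'\varepsilon}-1+o(1))\bar\chi(0)$. By the first inequality in \eqref{eq:escape}, the probability that the walk is never stopped is at most $2p^{-1}(e^{\lambda'\varepsilon}-1)+o(1)$. This proves \eqref{eq:stick}.
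\end{proof}

\section{Limit $N\to\infty$ and proof of the main result}\label{sec:limit}

\subsection{Finitely many paths}

Consider $K$ free $u$-walks which move independently, except when two of them arrive at the same vertex. At such a \emph{meeting}, with probability $x(u)y(u)$ they leave along the two outgoing edges, and otherwise the whole process is killed. This makes sense by \eqref{eq:kill}. It is the stochastic six-vertex model \cite{GS92} with killing.

Fix $s<s'$, and let $n$ be the length of the corresponding interval of lattice times. Prescribe the $K$ incoming and the $K$ outgoing edges. By \eqref{eq:P}, the probability of a trajectory with these boundary data is its six-vertex weight (with all vertex weights divided by $a$) times a factor which depends only on the data. Let $\mathsf Q$ be the measure given by these probabilities, divided by the probability that $K$ independent walks have the same boundary data.

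\begin{lemma}\label{lem:finite}
Suppose that at both ends the scaled boundary data converge to strictly ordered vectors. Then $\mathsf Q$ converges weakly to the measure $\mathsf W$, which is the law of $K$ independent Brownian bridges of variance $2$ restricted to the event that they do not intersect.
\end{lemma}
\begin{proof}
On trajectories without meetings, $\mathsf Q$ is the law of independent bridges. This part converges to $\mathsf W$ by the invariance principle, as the boundary of the nonintersection event is a null set. The normalization in $\mathsf Q$ is of order $n^{-K/2}$. So it remains to show that the probability to have a meeting and to arrive at the given endpoint is $o(n^{-K/2})$. Rotation by $180^\circ$ changes the probability of a trajectory by a bounded factor, so we may assume that there is a meeting before the time $n/2$.

Between meetings the walks are independent. Hence the time from one meeting to the next is stochastically bounded by the time needed for two independent walks which have just separated to meet again. The latter is finite, and its law does not depend on $N$. Each meeting is fatal with a fixed positive probability. Therefore the probability to have a meeting before $n/2$ and to survive until $3n/4$ is $o(1)$.

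It remains to bound by $Cn^{-K/2}$ the probability of arriving at the endpoint from an arbitrary state at time $3n/4$. Draw lines of slope $\mu$ through the $K$ final positions. Let $\mathcal B_r$ be the set of states in which each walk is within $r\sqrt n$ of its line, and take $\delta$ so small that there are no meetings in $\mathcal B_{3\delta}$. Consider the successive visits to $\mathcal B_\delta$ which are separated by exits from $\mathcal B_{2\delta}$. After each of them the process stays in $\mathcal B_{2\delta}$ until the time $n$ with probability bounded below. So the expected number of visits is bounded.

A trajectory which arrives at the endpoint moves freely after the start of its last visit. Each visit starts either at time $3n/4$, or at a state in which some walk is at distance at least $\delta\sqrt n-2$ from its line. By the Gaussian upper bound, the probability that free walks go from such a state to the endpoint is at most
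\[
Cn^{-K/2}+C\sup_{l\ge1}\,l^{-K/2}e^{-\delta^2n/(Cl)}\le Cn^{-K/2}.
\]
Summing over the visits completes the proof.
\end{proof}

\subsection{Brownian Gibbs property}

\begin{proposition}\label{prop:BG}
Almost surely, $\LL_1>\LL_2>\ldots$ everywhere. For all $K$ and $s<s'$, conditionally on the rest of the ensemble, the curves $\LL_1,\ldots,\LL_K$ on $[s,s']$ are Brownian bridges of variance $2$ conditioned to avoid each other and $\LL_{K+1}$.
\end{proposition}
\begin{proof}
Let $O=O_{K,s,s'}$ be the open set of ensembles in which the first $K$ curves are strictly ordered at $s$ and $s'$, and the $K$-th curve is strictly above the next one on $[s,s']$. For a function $\Gamma$ of the ensemble, write $\mathsf Q(\Gamma)$ and $\mathsf W(\Gamma)$ for its integrals over the first $K$ curves on $[s,s']$, with the rest of the ensemble fixed.

Let $\Gamma_1,\Gamma_2$ be bounded continuous functions which vanish unless the inequalities defining $O$ hold with a fixed margin and the endpoints lie in a fixed compact set. In the six-vertex model, the conditional law of the first $K$ paths is proportional to $\mathsf Q$ on the set of trajectories which do not touch $X_{K+1}$. So the conditional mean of $\Gamma_i(\X)$ is $\mathsf Q(\Gamma_i)$ times a factor which does not depend on $i$. Hence
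\[
\E\bigl[\Gamma_1(\X)\,\mathsf Q(\Gamma_2)\bigr]=\E\bigl[\Gamma_2(\X)\,\mathsf Q(\Gamma_1)\bigr].
\]
By Lemma \ref{lem:finite}, the $\mathsf Q(\Gamma_i)$ are uniformly bounded, and converge to $\mathsf W(\Gamma_i)$ along convergent sequences of ensembles. Therefore $\E[\Gamma_1(\LL)\mathsf W(\Gamma_2)]=\E[\Gamma_2(\LL)\mathsf W(\Gamma_1)]$. By the monotone class theorem, this extends to all measurable $\Gamma_i\ge0$ which vanish outside $O$. On $O$ we have $\mathsf W(\mathbf 1_O)>0$. Taking $\Gamma_2=\mathbf 1_O$ and $\Gamma_1=\Gamma\,\mathbf 1_O/\mathsf W(\mathbf 1_O)$, we get
\begin{equation}\label{eq:partial}
\E\bigl[\Gamma(\LL)\mathbf 1_O(\LL)\bigr]=\E\Bigl[\mathbf 1_O(\LL)\,\frac{\mathsf W(\Gamma\,\mathbf 1_O)}{\mathsf W(\mathbf 1_O)}\Bigr].
\end{equation}
In particular, almost surely on the event $\LL\in O$, the first $K$ curves do not touch on $[s,s']$.

Suppose that $\LL_k(s_0)=\LL_{k+1}(s_0)$ for some $k$ and $s_0$. By Proposition \ref{prop:finite}, there is $K>k$ with $\LL_K(s_0)>\LL_{K+1}(s_0)$. By continuity and Proposition \ref{prop:gaps}, there are rational $s<s_0<s'$ with $\LL\in O_{K,s,s'}$. There are countably many such triples $(K,s,s')$, so this has probability zero. Thus $\LL\in O$ almost surely for every triple, and \eqref{eq:partial} is the desired property.
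\end{proof}

\subsection{Identification of the limit}

We use the following results, stated for Brownian variance $2$.

\begin{theorem}[\cite{AH23}]\label{thm:AH}
Let $\LL$ be a line ensemble with the Brownian Gibbs property. Suppose that for every $\varepsilon>0$ there is $C_\varepsilon$ such that $\Prob(|\LL_1(s)+s^2|\le\varepsilon s^2+C_\varepsilon)\ge1-\varepsilon$ for all $s$. Then $\LL$ has the same law as $(\A_k(s)-s^2+\mathfrak ls+\mathfrak c)_{k,s}$, where the random pair $(\mathfrak l,\mathfrak c)$ is independent of $\A$.
\end{theorem}

The law of $\A_1(0)$ is the GUE Tracy--Widom distribution \cite{TW94}, whose upper tail at $r$ is asymptotic to $(16\pi r^{3/2})^{-1}e^{-4r^{3/2}/3}$. The variable $2^{2/3}\max_s(\A_1(s)-s^2)$ has the GOE Tracy--Widom distribution \cite{Joh03}. Finally, let $\mathfrak B$ be an independent standard two-sided Brownian motion, and put
\[
G_\theta=\max_s\bigl(\A_1(s)-s^2+\sqrt2\,\mathfrak B(s)+2\theta s^+\bigr).
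\]
Then $G_0$ has the Baik--Rains distribution \cite{CFS18}, whose mean is zero \cite{BR00}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:parabola} and \ref{prop:BG}, Theorem \ref{thm:AH} applies to every subsequential limit. It remains to show that $\mathfrak l=\mathfrak c=0$. By Proposition \ref{prop:parabola}, the family $\A_1(s)+\mathfrak ls+\mathfrak c$, $s\in\R$, is tight. Since $\A_1$ is stationary, $\mathfrak l=0$.

For large $\theta$ we have
\[
\E e^{\theta\A_1(0)}\ge e^{\theta^3/4}\,\Prob\bigl(\A_1(0)>\theta^2/4\bigr)\ge C^{-1}\theta^{-3}e^{\theta^3/12}.
\]
So Proposition \ref{prop:upper} gives $\E e^{\theta\mathfrak c}\le C\theta^3$, and hence $\mathfrak c\le0$ almost surely.

Now take $\lambda=0$ and $0<\theta\le1$ in Proposition \ref{prop:lower}. By \eqref{eq:tent} and \eqref{eq:Wbound}, the point where $G$ is attained is tight, so $G$ converges in distribution to $\mathfrak c+G_\theta$. Thus $\E e^{-\theta(\mathfrak c+G_\theta)}\le1$, which implies $\E\,\mathfrak c\ge-\E G_\theta$. We have
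\[
G_0\le G_\theta\le\max_s\bigl(\A_1(s)-s^2+3|s|\bigr)+\max_s\bigl(\sqrt2\,\mathfrak B(s)-|s|\bigr),
\]
and the right-hand side is integrable. Letting $\theta\to0$ gives $\E\,\mathfrak c\ge-\E G_0=0$. Therefore $\mathfrak c=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first claim is immediate. For $u=\alpha/2$ we have $\mu=0$, so the quantity in the second claim is $2^{2/3}\max_s\X_1(s)$. By \eqref{eq:tent}, the point where the maximum is attained is tight. Hence $\max_s\X_1(s)$ converges in distribution to $\max_s(\A_1(s)-s^2)$.
\end{proof}

\section{Extensions and open questions}\label{sec:open}

\subsection{Other boundary conditions}

Section \ref{sec:maps} applies to arbitrary Gibbs measures in the rectangle. The domain wall measure enters only through Theorem \ref{thm:moment} and the reflection symmetry.

\begin{question}
Does an analogue of Theorem \ref{thm:moment} hold for general boundary data on the top and right sides, when no determinantal formula is available?
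\end{question}

\subsection{The limit $\Delta\to1$}

Contacts disappear in Lemma \ref{lem:finite} because of the strict inequality \eqref{eq:kill}. If $\alpha+\beta\to\pi$ as $N\to\infty$, the killing becomes weak.

\begin{question}
Is there a scaling of $\Delta\to1$ under which the outer paths converge to Brownian curves which touch and are penalized by their intersection local time?
\end{question}

\subsection{Iterated sweeps as a growth process}

We used only one-sided bounds for confined walks, and did not identify their scaling limit.

\begin{question}
Do the paths $\X^{(i)}_k$ converge jointly to the Airy line ensemble together with Brownian motions reflected off it, as in \cite{War07}?
\end{question}

\end{document}
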